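\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,euscript}
\numberwithin{equation}{section}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LMA}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{CORO}[THM]{Corollary}

\newcommand{\per}{\mathrm{per}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\zero}{\boldsymbol{0}}
\newcommand{\A}{\EuScript{A}}
\newcommand{\B}{\EuScript{B}}
\newcommand{\I}{\EuScript{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bx}{\mathbin{\square}}

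\begin{document}

\title[The BK inequality for mixed discriminants]{The BK inequality for mixed discriminants,\\
exclusion processes and random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the van den Berg--Kesten (BK) inequality for every measure whose
generating polynomial is a multiaffine mixed discriminant of positive
semidefinite matrices. These measures are strongly Rayleigh, and their class is
closed under conditioning, external fields and partial symmetrization. It follows
that the symmetric exclusion process, started from a deterministic or product
state on any graph, satisfies the BK inequality at all times. We also prove a BK
inequality for uniformly random permutations, which contains both Reimer's
theorem and the theorem of van den Berg and Jonasson on subsets of fixed size.
There are applications to monotone column permanents, descent tops and random
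tableaux. For an arbitrary strongly Rayleigh measure we obtain the inequality only
after a random half of the coordinates has been overwritten.
\end{abstract}

\maketitle

\section{The disjoint occurrence problem.}

Let $\A$ be a subset of a product $\Omega_1\times\cdots\times\Omega_n$, and write
$[n]=\{1,\ldots,n\}$. A set $F\subseteq[n]$ is a \emph{witness} for $\A$ at
$\omega$ if every point that agrees with $\omega$ on $F$ lies in $\A$. The
\emph{disjoint occurrence} $\A\bx\B$ is the set of points at which $\A$ and $\B$
have disjoint witnesses. For increasing events $\A,\B\subseteq 2^{[n]}$ this
reads
$$
\A\bx\B=\{F\cup G:\ F\in\A,\ G\in\B,\ F\cap G=\emptyset\}.
$$
A probability measure $\mu$ on $2^{[n]}$ has the \emph{BK property} if
\begin{equation}\label{bk}
\mu(\A\bx\B)\leq\mu(\A)\,\mu(\B)
\end{equation}
for all increasing $\A$ and $\B$. Van den Berg and Kesten \cite{BK} proved this
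for product measures, and it is one of the basic tools of percolation theory.
Reimer \cite{Re} showed that for product measures the events need not be
increasing. The special case of (\ref{bk}) in which $\A$ and $\B$ depend on
disjoint sets of coordinates is called \emph{negative association}.

A polynomial is \emph{stable} if it is zero, or has no zero at which all the
variables have positive imaginary part. The measure $\mu$ is \emph{strongly
Rayleigh} if its generating polynomial $\sum_S\mu(S)\z^S$ is stable, where
$\z^S=\prod_{j\in S}z_j$. Borcea, Br\"and\'en and Liggett \cite{BBL} proved that
such measures are negatively associated, and that the symmetric exclusion process
preserves their class. Br\"and\'en, Haglund, Visontai and Wagner \cite{BHVW}
proved that $\per(z_j+a_{ij})$ is stable when the columns of the real matrix
$(a_{ij})$ are weakly decreasing, and they finish by deducing negative
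association for permanents. The natural next question is the following.\\

\noindent\textbf{The Strongly Rayleigh BK Problem.}\\
Does every strongly Rayleigh measure have the BK property?\\

For determinantal measures the question was asked by Lyons \cite{Ly}, and Goldman
\cite{Go} obtained partial results. Van den Berg and Jonasson \cite{BJ} proved
(\ref{bk}) for weighted random subsets of fixed size, and remarked that the
methods based on zeros of polynomials had not been made to work for it. It is also
known for pivotal sampling \cite{Jo}, for the antiferromagnetic Curie--Weiss model
\cite{BG}, and for boundaries of random bipartite matchings \cite{Me}.
Markstr\"om \cite{Ma} showed that negative association does not imply the BK
property. He also showed that the property can be destroyed by conditioning or by
an external field, so one cannot simply carry it through the operations by which
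stable polynomials are built.

We find a class of stable polynomials that survives these operations and has the
BK property. Consider the polynomials
\begin{equation}\label{disc}
c\,\frac{\partial^m}{\partial t_1\cdots\partial t_m}
\det\Big(M_0+\sum_{j=1}^n z_jM_j+\sum_{i=1}^m t_iK_i\Big)
\bigg|_{t_1=\cdots=t_m=0},
\end{equation}
in which $c\geq0$, all the matrices are positive semidefinite Hermitian of a
common size $r$, and $M_1,\ldots,M_n$ have rank at most one. The integers
$m,r\geq0$ are arbitrary. The coefficients of (\ref{disc}) are nonnegative
multiples of mixed discriminants. We call a polynomial \emph{discriminantal} if
it is a coefficientwise limit of polynomials (\ref{disc}), and we call a measure
discriminantal if its generating polynomial is.

\begin{THM}\label{main}
Every discriminantal probability measure has the BK property.
\end{THM}

The main application is to the process that motivated \cite{BBL}. Let $E$ be a
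finite or countable set, with rates $c(u,v)=c(v,u)\geq0$ such that
$\sup_u\sum_v c(u,v)<\infty$. In the \emph{symmetric exclusion process} on $2^E$
the contents of the sites $u$ and $v$ are exchanged at rate $c(u,v)$. We also
allow \emph{reservoirs}: particles are created and destroyed at bounded rates
that depend only on the site.

\begin{THM}\label{sep}
Start a symmetric exclusion process, with or without reservoirs, from a
deterministic configuration or a product measure. Then its law at every time
satisfies \textup{(\ref{bk})} for all increasing Borel events. So does every weak
limit of these laws.
\end{THM}

For instance, the occupied sites contain $k$ disjoint crossings of a region with
probability at most the $k$-th power of the probability of one crossing.

Our method also applies to the random permutation that underlies the permanent.

\begin{THM}\label{perm}
Let $\sigma$ be uniform in the symmetric group $\Sym_n$, and let
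$\xi_1,\ldots,\xi_n$ take values in a finite set $\Xi$, with
$\sigma,\xi_1,\ldots,\xi_n$ independent. Let $\mu$ be the law of
$((\sigma(j),\xi_j))_{j\in[n]}$ on $([n]\times\Xi)^n$. Then \textup{(\ref{bk})}
holds whenever $\A$ and $\B$ are both decreasing, or both increasing, in the
$[n]$-valued components.
\end{THM}

No monotonicity in the $\xi_j$ is assumed, so events that ignore $\sigma$ give
Reimer's theorem. Events that depend only on $\{j:\sigma(j)\leq k\}$ give the
theorem of \cite{BJ} for uniform $k$-subsets. Events that depend on disjoint sets
of coordinates give the negative association of permutation distributions, due to
Joag-Dev and Proschan \cite{JP}. The events $\sigma(1)=1$ and $\sigma(2)=2$ show
that monotonicity in $\sigma$ cannot be dropped.

We do not solve the Strongly Rayleigh BK Problem in full. For an arbitrary
strongly Rayleigh measure we prove only the weaker Proposition \ref{noise}.

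Section 2 gives the closure properties of discriminantal polynomials. In Section
3 we write a discriminantal measure as a mixture of determinantal measures that
all give the same probability to a prescribed event. We then express the
probabilities in these components as dimensions of spaces of theta functions, and
prove (\ref{bk}) by moving one space relative to another. Section 4 contains the
proofs of Theorems \ref{sep} and \ref{perm}, and the applications.

\section{Discriminantal polynomials.}

If $v_1,\ldots,v_N$ are the columns of an $r$-by-$N$ matrix $C$, then the
Cauchy--Binet formula gives
\begin{equation}\label{CB}
\det\Big(\sum_{j=1}^N z_jv_jv_j^*\Big)=\sum_{|S|=r}|\det C_S|^2\,\z^S,
\end{equation}
where $C_S$ consists of the columns indexed by $S$. Writing $M_0$ and the $K_i$
as sums of matrices $vv^*$, we see that discriminantal polynomials have
nonnegative coefficients, and are \emph{multiaffine}: of degree at most one in
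each variable. They are also stable, because (\ref{CB}) is stable and stability
is preserved by nonnegative directional derivatives, real specializations and
limits \cite{BB}.

A probability measure on $2^{[n]}$ is \emph{determinantal} if there is a
Hermitian \emph{kernel} $Q$ with $0\preceq Q\preceq I$ such that the random set
contains $F$ with probability $\det Q[F]$, for every $F\subseteq[n]$. Here $Q[F]$
is the principal submatrix indexed by $F$. These measures form a compact set.

\begin{LMA}\label{det}
A probability measure is determinantal if and only if its generating polynomial
has the form \textup{(\ref{disc})} with $m=0$.
\end{LMA}
\begin{proof}
Let $p$ be the generating polynomial. The probability of containing $F$ is the
coefficient of $\w^F$ in $p(\one+\w)$. Suppose that $p$ has the stated form.
Write $M_j=v_jv_j^*$, let $C$ have columns $v_1,\ldots,v_n$, and put
$M=M_0+CC^*$. Then $M$ is invertible because $p(\one)=1$, and
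$$
p(\one+\w)=\det(I+\mathrm{diag}(\w)\,Q),\qquad Q=C^*M^{-1}C.
$$
Since $CC^*\preceq M$ we have $0\preceq Q\preceq I$. For the converse take
$C=Q^{1/2}$ and $M_0=I-Q$.
\end{proof}

\begin{LMA}\label{ops}
The class of discriminantal polynomials is closed under the following operations.\\
\textup{(a)}\ \textup{Products} of polynomials in disjoint sets of variables.\\
\textup{(b)}\ \textup{Substitution:}\ $z_j\mapsto az_j+b$, for $a,b\geq0$.\\
\textup{(c)}\ \textup{Differentiation:}\ $p\mapsto\sum_j c_j\,\partial p/\partial z_j$,
for $c_1,\ldots,c_n\geq0$.\\
\textup{(d)}\ \textup{Truncation:}\ taking the homogeneous part of degree $k$.\\
\textup{(e)}\ \textup{Complementation:}\
$p\mapsto z_1\cdots z_n\,p(1/z_1,\ldots,1/z_n)$.
\end{LMA}
\begin{proof}
The operations are continuous, so we need only consider polynomials (\ref{disc}).
For (a) use block diagonal matrices. For (b) replace $M_j$ by $aM_j$ and $M_0$ by
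$M_0+bM_j$. For (c) append $K_{m+1}=\sum_j c_jM_j$.

If $M_0$ is replaced by $yM_0$, then (\ref{disc}) becomes homogeneous of degree
$r-m$ in $(y,\z)$. Its part of degree $k\leq r-m$ in $\z$ is the coefficient of
$y^{r-m-k}$. Up to a positive factor, this is obtained by appending $r-m-k$
copies of $M_0$ to the $K_i$ and then replacing $M_0$ by $0$. This proves (d).

For (e), write $M_0,K_1,\ldots,K_m$ as sums of matrices $v_jv_j^*$ over disjoint
nonempty sets $B_0,B_1,\ldots,B_m$ of new indices. Together with
$M_j=v_jv_j^*$ for $j\in[n]$, this gives an $r$-by-$N$ matrix $C$, and
$$
p=c\sum_S|\det C_S|^2\,\z^{S\cap[n]},
$$
summed over the $r$-sets $S$ with $|S\cap B_i|=1$ for $1\leq i\leq m$. We may
assume that $p\neq0$, so $C$ has rank $r$. Let the rows of $C'$ be a basis for the
orthogonal complement of the row space of $C$. Then $|\det C'_{[N]\setminus S}|$
is a fixed positive multiple of $|\det C_S|$. Take the polynomial (\ref{CB}) for
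$C'$, and apply $(\sum_{j\in B_i}\partial/\partial z_j)^{|B_i|-1}$ for each
$1\leq i\leq m$. Then set the variables indexed by $B_1,\ldots,B_m$ to $0$ and
those indexed by $B_0$ to $1$. The result is a positive multiple of the
complement of $p$, and it is discriminantal by (b) and (c).
\end{proof}

In terms of measures, we may take marginals, impose external fields, condition on
coordinates, and condition on the cardinality. We may also condition on the
number of points in a subset and observe the points outside it.

The next result is the analogue of the sufficient condition of Borcea and
Br\"and\'en \cite{BB} for an operator to preserve stability. The proof is theirs,
and goes back to Lieb and Sokal \cite{LS}.

\begin{PROP}\label{symbol}
Let $T$ be a linear map from multiaffine polynomials in $\z$ to multiaffine
polynomials in $\x$. If $G_T(\x,\w)=T\prod_{j}(z_j+w_j)$ is discriminantal, then
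$T$ maps discriminantal polynomials to discriminantal polynomials.
\end{PROP}
\begin{proof}
Since $G_T=\sum_S T(\z^S)\,\w^{[n]\setminus S}$, we have
$$
Tp=\prod_{j=1}^n\Big(\frac{\partial}{\partial z_j}+\frac{\partial}{\partial w_j}\Big)
\big(p(\z)\,G_T(\x,\w)\big)\Big|_{\z=\w=\zero}.
$$
Apply Lemma \ref{ops}(a,b,c).
\end{proof}

\begin{CORO}\label{swap}
Let $p$ be discriminantal, and let $p'$ be obtained from $p$ by exchanging two
variables. Then $\theta p+(1-\theta)p'$ is discriminantal for $0\leq\theta\leq1$.
\end{CORO}
\begin{proof}
Let the variables be the first two. Then $G_T$ is the product of
$\prod_{j>2}(x_j+w_j)$ and
$$
x_1x_2+w_1w_2+\theta(x_1w_2+x_2w_1)+(1-\theta)(x_1w_1+x_2w_2).
$$
Put $a=\sqrt\theta$ and $b=\sqrt{1-\theta}$. The displayed polynomial is
(\ref{CB}) with the vectors $(1,0)$, $(0,1)$, $(a,b)$, $(-b,a)$ attached to
$x_1,x_2,w_1,w_2$, in this order.
\end{proof}

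\section{Proof of Theorem \ref{main}.}

\subsection{Reduction to determinantal measures.}

A mixture of measures with the BK property need not have the property. It does
satisfy (\ref{bk}) if all the components give the same probability to $\A$, and
the following theorem lets us arrange this. The idea of decomposing a measure
while holding one integral fixed is borrowed from the localization lemma of
Lov\'asz and Simonovits \cite{LoS}.

\begin{THM}\label{local}
Let $\mu$ be a discriminantal probability measure and let $f:2^{[n]}\to\RR$. Then
$\mu$ is a mixture of determinantal measures $\nu$, each of which satisfies
$\int f\,d\nu=\int f\,d\mu$.
\end{THM}
\begin{proof}
First let the generating polynomial $p$ have the form (\ref{disc}). Define a
linear functional on multiaffine polynomials by
$\ell(\z^S)=f(S)-\int f\,d\mu$, so that $\ell(p)=0$. We show by induction on $m$
that any polynomial (\ref{disc}) in the kernel of $\ell$ is a finite sum of
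polynomials (\ref{disc}) with $m=0$ in the kernel of $\ell$. Discarding the zero
terms and normalizing the others then gives the result, by Lemma \ref{det}.

Let $m\geq1$, and write $p[K]$ for the polynomial obtained when $K_m$ is replaced
by a Hermitian matrix $K$. This is linear in $K$, so $\ell(p[K])=\tr(DK)$ for some
Hermitian $D$. Put $R=K_m^{1/2}$. The Hermitian matrix $RDR$ has trace zero, and
hence there is an orthonormal basis $u_1,\ldots,u_r$ with $u_k^*RDRu_k=0$ for all
$k$. (One such unit vector exists by the intermediate value theorem, and the
compression to its orthogonal complement again has trace zero.) With $v_k=Ru_k$
we obtain
$$
p=\sum_{k=1}^r p[v_kv_k^*],\qquad \ell(p[v_kv_k^*])=0.
$$
For $v\neq0$ and any matrix $Y$, the derivative of $\det(Y+tvv^*)$ in $t$ is
$|v|^2$ times the determinant of the compression of $Y$ to $v^\perp$. Compression
preserves positive semidefiniteness and does not increase rank. So each
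$p[v_kv_k^*]$ has the form (\ref{disc}) with $m-1$ in place of $m$, and the
induction is complete.

In general $\mu$ is a limit of probability measures $\mu_k$ of the kind just
treated. Their mixing measures live on the compact set of determinantal measures,
so a subsequence of them converges weakly to some $\pi$. Then
$\mu=\int\nu\,d\pi(\nu)$, and the continuous function
$\nu\mapsto|\int f\,d\nu-\int f\,d\mu|$ has integral zero against $\pi$.
\end{proof}

\subsection{A problem about subspaces.}

We shall represent events by subspaces, and probabilities by normalized
dimensions. Reimer's proof \cite{Re} also counts dimensions, and the use of a
generic change of coordinates is familiar from algebraic shifting \cite{Ka}. The
point of the next lemma is that its hypothesis need only be checked for very small
motions.

\begin{LMA}\label{move}
Let $V$ be a finite-dimensional Hermitian space with subspaces $U$ and $W$, and
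let $\Gamma$ be a group of unitary operators acting irreducibly on $V$. Let
$(W_x)$ be a family of subspaces of $V$, indexed by a connected complex manifold,
such that:\\
\textup{(i)}\ $W_x$ is the common kernel of a family of linear functionals, each
holomorphic in $x$;\\
\textup{(ii)}\ for every $g\in\Gamma$, the subspace $gW$ is one of the $W_x$;\\
\textup{(iii)}\ $\dim(U\cap W_x)\geq d$ for all $x$ in some nonempty open set.\\
Then $d\cdot\dim V\leq\dim U\cdot\dim W$.
\end{LMA}
\begin{proof}
Evaluate the functionals on a basis of $U$. The inequality in (iii) says that all
minors of order $\dim U-d+1$ of the resulting matrix vanish. These minors are
holomorphic in $x$, so they vanish everywhere. Hence $\dim(U\cap gW)\geq d$ for
all $g\in\Gamma$.

Let $P_U$ and $P_W$ be the orthogonal projections. Using an orthonormal basis of
$U$ that extends one of $U\cap gW$, we get $\tr(P_U\,gP_Wg^{-1})\geq d$. By
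continuity this holds on the closure of $\Gamma$, which is a compact group. By
Schur's lemma the Haar average of $gP_Wg^{-1}$ is the scalar $\dim W/\dim V$.
Averaging the inequality gives the result.
\end{proof}

\subsection{Theta functions.}

Let $\Lambda=\ZZ[\ii]^n$ and $X=\CC^n/\Lambda$. Let $H$ be an $n$-by-$n$ Hermitian
matrix with entries in $2\ZZ[\ii]$, and write $H(z,x)=x^*Hz$. For $x\in\CC^n$
define an operator on entire functions by
$$
(\tau^H_xf)(z)=\exp\Big(\pi H(z,x)-\frac\pi2H(x,x)\Big)f(z-x).
$$
Direct calculation gives $\tau_x^{H+H'}(ff')=(\tau_x^Hf)(\tau_x^{H'}f')$ and
\begin{equation}\label{comm}
\tau^H_x\tau^H_y=e^{-\pi\ii\Im H(x,y)}\,\tau^H_{x+y}
=e^{-2\pi\ii\Im H(x,y)}\,\tau^H_y\tau^H_x.
\end{equation}
Let $\Theta(H)$ be the space of entire functions fixed by $\tau^H_\lambda$ for all
$\lambda\in\Lambda$. The solutions of the same equations on $\Lambda$-invariant
open sets are the local sections of a holomorphic line bundle $L(H)$ on $X$. We
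need the following classical theorem.

\begin{PROP}[Sections 3 and 16 of \cite{Mu}; Chapter 3 of \cite{BL}]\label{RR}
If $H$ is positive definite, then $\dim\Theta(H)=\det H$, and the cohomology of
$L(H)$ vanishes in all positive degrees.
\end{PROP}

The dimension is usually given as the Pfaffian of the alternating form $\Im H$ on
$\Lambda$. For our lattice this form has determinant $(\det H)^2$.

For $H$ positive definite put $\Lambda^*=H^{-1}\Lambda$. This is the lattice dual
to $\Lambda$ with respect to $\Im H$, and it contains $\Lambda$ with index
$(\det H)^2$. The next lemma is the well-known irreducibility of the theta group
representation.

\begin{LMA}\label{irred}
Let $H$ be positive definite. The operators $c\tau^H_x$ with $|c|=1$ and
$x\in\Lambda^*$ form a group that acts unitarily and irreducibly on $\Theta(H)$.
\end{LMA}
\begin{proof}
By (\ref{comm}) they form a group and commute with each $\tau^H_\lambda$, so they
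act on $\Theta(H)$. They preserve $\int_X|f(z)|^2e^{-\pi H(z,z)}dz$, since
$\tau^H_x$ translates the integrand. If $x\in\Lambda^*\setminus\Lambda$, then
$\Im H(x,y)\notin\ZZ$ for some $y\in\Lambda^*$, and (\ref{comm}) shows that
$\tau^H_x$ has trace zero on $\Theta(H)$. So representatives of
$\Lambda^*/\Lambda$ give $(\det H)^2$ operators that are orthogonal for the trace
inner product. By Proposition \ref{RR} they span all operators on $\Theta(H)$.
\end{proof}

Now let $\nu$ be a determinantal measure whose kernel $Q$ has entries in
$\QQ(\ii)$ and satisfies $0\prec Q\prec I$. Choose an even integer $N>0$ such that
$$
H=N(I-Q)^{-1}
$$
has entries in $2\ZZ[\ii]$. For $F\subseteq[n]$ let $I_F$ be the diagonal
projection onto the coordinates in $F$, and put $H_F=H-NI_F$. Every $H_F$ is
positive definite, because $H\succ NI$. Moreover
\begin{equation}\label{minor}
\frac{\det H_F}{\det H}=\det\big(I-I_F(I-Q)\big)=\det Q[F].
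\end{equation}

Fix a nonzero function $s$ of one variable in the space $\Theta(N)$ of the
$1$-by-$1$ matrix $(N)$. Then $s_F(z)=\prod_{j\in F}s(z_j)$ lies in
$\Theta(NI_F)$. For an increasing event $\A\subseteq2^{[n]}$, let $\I_\A$ be the
sheaf of ideals generated by the $s_F$ with $F\in\A$. Each $s_F$ is periodic up to
nowhere vanishing factors, so $\I_\A$ descends to $X$. Let $U(\A)$ be the space of
those $f\in\Theta(H)$ whose germ at every point lies in $\I_\A$.

These ideals are locally monomial. Fix $a\in\CC^n$, and let $k_j\geq0$ be the
order of vanishing of $s$ at $a_j$. Near $a$, the function $s_F$ is a unit times
$\prod_{j\in F}(z_j-a_j)^{k_j}$. So for a convergent power series,
\begin{equation}\label{germ}
\sum_\alpha c_\alpha(z-a)^\alpha\in\I_\A
\quad\Longleftrightarrow\quad
c_\alpha=0\ \text{ whenever }\ \{j:\alpha_j\geq k_j\}\notin\A.
\end{equation}

\begin{LMA}\label{dim}
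For every increasing event $\A$,
$$
\dim U(\A)=\nu(\A)\det H
\qquad\text{and}\qquad
U(\A)=\sum_{F\in\A}s_F\,\Theta(H_F).
$$
\end{LMA}
\begin{proof}
Put $L_\A=\I_\A\otimes L(H)$, so that $U(\A)$ is the space of global sections of
$L_\A$. We use induction on $|\A|$, proving at the same time that $L_\A$ has no
cohomology in positive degrees. The case $\A=\emptyset$ is trivial. If $\A$ has a
unique minimal member $F$, then multiplication by $s_F$ is an isomorphism from
$L(H_F)$ to $L_\A$. All three assertions then follow from Proposition \ref{RR} and
(\ref{minor}).

Otherwise, choose two different minimal members of $\A$. Removing the first gives
an increasing event $\A'$, and removing the second gives $\A''$. Then
$\A=\A'\cup\A''$, and by (\ref{germ}) there is an exact sequence of sheaves
$$
0\longrightarrow L_{\A'\cap\A''}\longrightarrow L_{\A'}\oplus L_{\A''}
\longrightarrow L_\A\longrightarrow0.
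$$
By induction the first two terms have no higher cohomology. The long exact
sequence shows that $L_\A$ has none either, and that the global sections form a
short exact sequence. Thus $U(\A)=U(\A')+U(\A'')$, and its dimension is
$\big(\nu(\A')+\nu(\A'')-\nu(\A'\cap\A'')\big)\det H=\nu(\A)\det H$.
\end{proof}

\subsection{Completion of the proof.}

\begin{PROP}\label{base}
Every determinantal measure $\nu$ has the BK property.
\end{PROP}
\begin{proof}
Both sides of (\ref{bk}) are continuous in the kernel, so we may assume that $Q$
is as in the previous subsection. Let $\A$ and $\B$ be increasing. We apply Lemma
\ref{move} with $V=\Theta(H)$, $U=U(\A)$, $W=U(\B)$, the group of Lemma
\ref{irred}, and $d=\dim U(\A\bx\B)$.

For $x\in\CC^n$, let $W_x$ be the space of those $f\in\Theta(H)$ for which every
germ of $z\mapsto f(z+x)$ lies in $\I_\B$. By (\ref{germ}), this asks for the
vanishing of certain derivatives of $f$ at points $a+x$, so (i) holds. If
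$x\in\Lambda^*$, then $(\tau^H_xf)(z+x)$ is $f(z)$ times a nowhere vanishing
function. Hence $W_x=\tau^H_xW$, which is (ii).

It remains to check (iii). By Lemma \ref{dim}, $U(\A\bx\B)$ has a basis of
functions
$$
f=s_F\,s_G\,u,\qquad F\in\A,\quad G\in\B,\quad F\cap G=\emptyset,\quad
u\in\Theta(H_{F\cup G}).
$$
We translate the factor $s_G$ by $x$, and compensate by translating $u$. Put
$$
y=-NH_{F\cup G}^{-1}I_Gx,\qquad
f_x=s_F\cdot\big(\tau_x^{NI_G}s_G\big)\cdot\big(\tau_y^{H_{F\cup G}}u\big).
$$
Since $F$ and $G$ are disjoint, $H=NI_F+NI_G+H_{F\cup G}$. So for
$\lambda\in\Lambda$ we may apply $\tau_\lambda^H$ factor by factor, and
(\ref{comm}) gives
$$
\tau^H_\lambda f_x
=\exp\Big(-2\pi\ii\Im\big((NI_Gx+H_{F\cup G}\,y)^*\lambda\big)\Big)f_x=f_x.
$$
Thus $f_x\in\Theta(H)$. Also $f_x(z)$ is divisible by $s_F(z)$, and $f_x(z+x)$ is
divisible by $s_G(z)$. Hence $f_x\in U\cap W_x$. As $x\to0$ we have $f_x\to f$
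pointwise, and therefore in the finite-dimensional space $\Theta(H)$. So the $d$
functions $f_x$ are linearly independent for all small $x$, which is (iii).

Lemma \ref{move} now gives
$\dim U(\A\bx\B)\cdot\det H\leq\dim U(\A)\cdot\dim U(\B)$. By Lemma \ref{dim},
this is (\ref{bk}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{local} to the indicator function of $\A$. This gives
$\mu=\int\nu\,d\pi(\nu)$, with each $\nu$ determinantal and $\nu(\A)=\mu(\A)$. By
Proposition \ref{base},
$$
\mu(\A\bx\B)=\int\nu(\A\bx\B)\,d\pi(\nu)
\leq\int\nu(\A)\,\nu(\B)\,d\pi(\nu)=\mu(\A)\,\mu(\B),
$$
as required.
\end{proof}

By Lemma \ref{ops}(e), the inequality also holds for two decreasing events.

\section{Further results.}

\subsection{The symmetric exclusion process.}

We first pass to infinite ground sets. Here $\A\bx\B$ is again the set of
disjoint unions of a member of $\A$ and a member of $\B$, which may now be
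infinite. If $\A$ and $\B$ are Borel then $\A\bx\B$ is analytic, and hence
measurable for the completion of any Borel probability measure.

\begin{LMA}\label{infinite}
Let $E$ be countable, and let $\mu$ be a probability measure on $2^E$ whose finite
marginals have the BK property. Then \textup{(\ref{bk})} holds for all increasing
Borel events.
\end{LMA}
\begin{proof}
First let $\A$ and $\B$ be closed. Choose finite sets $E_k$ increasing to $E$,
and put $\A_k=\{S:\ S\cup(E\setminus E_k)\in\A\}$. This event is increasing and
depends only on $E_k$, and the $\A_k$ decrease to $\A$. Define $\B_k$ likewise.
Then $\mu(\A\bx\B)\leq\mu(\A_k\bx\B_k)\leq\mu(\A_k)\mu(\B_k)$, and we let
$k\to\infty$.

In general, $\A\bx\B$ is the image under $(F,G)\mapsto F\cup G$ of the Borel set
of disjoint pairs in $\A\times\B$. This map has a measurable section, by the
Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}. Push $\mu$ forward along the
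section and use inner regularity. For each $\varepsilon>0$ this gives a compact
set of such pairs whose image has measure at least $\mu(\A\bx\B)-\varepsilon$.
The upward closures of its two projections are closed increasing subsets of $\A$
and $\B$, to which the first case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
First let $E$ be finite. The initial law is discriminantal, since its generating
polynomial is a product of factors $az_j+b$ with $a,b\geq0$. The generator is a
sum of terms of three kinds, and the semigroup of each term preserves
discriminantal measures. For exchange along one edge this is Corollary
\ref{swap}. Destruction at the site $j$ acts by
$z_j\mapsto\theta z_j+1-\theta$ with $0\leq\theta\leq1$, which is covered by Lemma
\ref{ops}(b). Creation is conjugate to destruction by complementation, so Lemma
\ref{ops}(e) applies. By the Lie product formula and closure under limits, the law
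at every time is discriminantal.

If $E$ is infinite, the law at time $t$ is the weak limit of the laws of the
processes restricted to finite sets $E_k$ increasing to $E$
\cite[Chapter I, Section 3]{Li}. Having discriminantal finite marginals is
preserved by weak limits. The result follows from Theorem \ref{main} and Lemma
\ref{infinite}.
\end{proof}

The proof applies to any initial law with discriminantal finite marginals.
Letting $t\to\infty$ covers the steady state of a finite connected system driven
by reservoirs at different densities. It also covers every exchangeable strongly
Rayleigh measure. Indeed, the cardinality under such a measure has a real-rooted
generating polynomial, so it has the same law as under some product measure.
Exclusion on the complete graph carries that product measure to the given one.

\subsection{Random permutations.}

For permutations there is a polynomial substitute for the theta functions. For
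each $m\in[n]$ choose linear functionals $\varphi_{m1},\ldots,\varphi_{mn}$ on
$\CC^m$, any $m$ of which are linearly independent. For example, identify $\CC^m$
with the polynomials of degree less than $m$, and evaluate at $1,\ldots,n$. For
$k\in[n]^n$ put
$$
Y(k)=\bigotimes_{m=1}^n\ \bigcap_{j:\,k_j<m}\ker\varphi_{mj}
\ \subseteq\ \CC^1\otimes\CC^2\otimes\cdots\otimes\CC^n.
$$
We regard a permutation $\sigma$ as the vector $(\sigma(1),\ldots,\sigma(n))$, and
compare vectors coordinatewise. Exactly $m-1$ entries of $\sigma$ are less than
$m$, so $Y(\sigma)$ is a line. Let $b_\sigma$ span it.

\begin{LMA}\label{basis}
The $b_\sigma$ form a basis of $\CC^1\otimes\cdots\otimes\CC^n$, and $Y(k)$ is
spanned by the $b_\sigma$ with $\sigma\leq k$.
\end{LMA}
\begin{proof}
For $\rho\in\Sym_n$, the functional $\bigotimes_m\varphi_{m,\rho^{-1}(m)}$ is
nonzero on $b_\sigma$ if and only if $\sigma(j)\geq\rho(j)$ for all $j$, that is,
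if and only if $\sigma=\rho$. So the $n!$ vectors $b_\sigma$ are independent, and
form a basis.

Clearly $b_\sigma\in Y(k)$ when $\sigma\leq k$, and
$$
\dim Y(k)=\prod_{m=1}^n\max\big\{0,\ m-|\{j:k_j<m\}|\big\}.
$$
This is the usual product formula for the number of permutations $\sigma\leq k$.
To see it, assign the values $n,n-1,\ldots,1$ in turn. The value $m$ must go to a
position $j$ with $k_j\geq m$, and exactly $n-m$ such positions have already been
used.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perm}]
Replacing $\sigma(j)$ by $n+1-\sigma(j)$ if necessary, we assume that the events
are decreasing. By continuity we may assume that the laws of the $\xi_j$ are
rational. Each $\xi_j$ is then a function of a uniform element of some $[N]$.
Witnesses remain witnesses when events are pulled back, so we may assume that
$\Xi=[N]$ and that each $\xi_j$ is uniform.

Let $V=\CC^1\otimes\cdots\otimes\CC^n\otimes(\CC^N)^{\otimes n}$. It has the basis
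$b_\sigma\otimes e_{\xi_1}\otimes\cdots\otimes e_{\xi_n}$, indexed by the equally
likely outcomes $(\sigma,\xi)$. Let $U$ and $W$ be spanned by the basis vectors of
the outcomes in $\A$ and in $\B$, respectively. The connected group
$\GL_1\times\cdots\times\GL_n\times(\GL_N)^n$ acts on $V$, and the product
$\Gamma$ of the corresponding unitary groups acts irreducibly. The subspaces
$W_g=gW$ satisfy (i) and (ii) of Lemma \ref{move}. It suffices to verify (iii)
near the identity, with $d$ the number of outcomes in $\A\bx\B$.

Let $(\sigma,\xi)$ be such an outcome. Choose $F$ so that $F$ is a witness for
$\A$ and $[n]\setminus F$ is a witness for $\B$. For
$g=(g_1,\ldots,g_n,h_1,\ldots,h_n)$, let $\ell(g)\subseteq V$ be the tensor
product of the spaces
$$
\bigcap_{j\in F:\,\sigma(j)<m}\ker\varphi_{mj}\ \cap
\bigcap_{j\notin F:\,\sigma(j)<m}g_m\ker\varphi_{mj}\qquad(m\in[n]),
$$
the lines $\CC e_{\xi_j}$ for $j\in F$, and the lines $\CC h_je_{\xi_j}$ for
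$j\notin F$. At the identity, $\ell(g)$ is spanned by the basis vector of
$(\sigma,\xi)$. Near the identity it is a line that depends continuously on $g$.
So the $d$ lines obtained in this way are independent for all $g$ near the
identity.

Put $k_j=\sigma(j)$ for $j\in F$, and $k_j=n$ otherwise. The product of the first
$n$ factors of $\ell(g)$ lies in $Y(k)$. By Lemma \ref{basis}, $\ell(g)$ therefore
lies in the span of the basis vectors of those $(\rho,\eta)$ that have
$\rho(j)\leq\sigma(j)$ and $\eta_j=\xi_j$ for all $j\in F$. These outcomes are in
$\A$, because $F$ is a witness and $\A$ is decreasing. Hence $\ell(g)\subseteq U$.
The same argument with $[n]\setminus F$ shows that $g^{-1}\ell(g)\subseteq W$.
Thus $\dim(U\cap gW)\geq d$ near the identity.
\end{proof}

\subsection{Arbitrary strongly Rayleigh measures.}

With no hypothesis beyond stability, we can prove (\ref{bk}) after adding noise.

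\begin{PROP}\label{noise}
Let $T\subseteq[n]$ have a strongly Rayleigh law, and fix $R\subseteq[n]$. Let
$S$ be obtained from $T$ by overwriting each coordinate with that of $R$,
independently with probability $1/2$. Then the law of $S$ has the BK property.
\end{PROP}
\begin{proof}
Let $D$ be the symmetric difference of $T$ and $R$. Given $T$, we have
$S=(T\cap R)\cup Z$, where $Z$ is a uniform subset of $D$. Put
$S'=(T\cap R)\cup(D\setminus Z)$, which has the same law as $S$. Let
$\A_T=\{Z\subseteq D:(T\cap R)\cup Z\in\A\}$, and define $\B_T$ likewise. If
$S\in\A\bx\B$ then $Z\in\A_T\bx\B_T$. Reimer's lemma (\cite{Re}; see
\cite[Proposition 1.3]{BJ}) states that
$$
|\A_T\bx\B_T|\leq|\{Z\in\A_T:\ D\setminus Z\in\B_T\}|.
$$
Hence $\PP(S\in\A\bx\B)\leq\PP(S\in\A,\ S'\in\B)$.

If $p$ is the generating polynomial of $T$, then that of the pair $(S,S')$ is
$$
p(\zeta_1,\ldots,\zeta_n)\prod_{j\in R}\frac{z_j+w_j}{2},
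$$
where $\zeta_j$ is the arithmetic mean of $z_j$ and $w_j$ for $j\notin R$, and
their harmonic mean for $j\in R$. Both means preserve the upper half-plane, so
this polynomial is stable. By \cite[Theorem 4.9]{BBL} the pair is negatively
associated. Therefore $\PP(S\in\A,\ S'\in\B)\leq\PP(S\in\A)\,\PP(S\in\B)$.
\end{proof}

\subsection{Monotone column permanents.}

Let $A=(a_{ij})$ be an $n$-by-$n$ real matrix with weakly decreasing columns.
Following \cite{BHVW}, we call $A$ a \emph{Ferrers matrix} if in addition its
entries are $0$ or $1$ and its rows are weakly increasing. We say that a nonzero
multiaffine polynomial with nonnegative coefficients has the BK property if its
normalized coefficients do.

\begin{CORO}\label{mcp}
Let $A$ have weakly decreasing columns.\\
\textup{(a)}\ If $A$ is a Ferrers matrix, then $\per(a_{ij}y_j+(1-a_{ij})x_i)$ and
$\per(z_j+a_{ij})$ are discriminantal. So they have the BK property, and keep it
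under conditioning and external fields.\\
\textup{(b)}\ If all entries of $A$ lie in $[0,1]$, then
$\per(a_{ij}y_j+1-a_{ij})$ has the BK property.\\
\textup{(c)}\ If each column of $A$ has all its entries in $[0,1]$ or all its
entries in $[1,\infty)$, then $\per(z_j+a_{ij})$ has the BK property.
\end{CORO}
\begin{proof}
(a) Write $P_A$ for the first polynomial, and use induction on $n$. The case
$n=1$ is clear. Replacing $(a_{ij})$ by the Ferrers matrix $(1-a_{ji})$ only
exchanges $\x$ and $\y$ in $P_A$, so we may assume that $a_{nn}=0$. Let $k$ count
the zeros in the last column, and let $A^\circ$ be the leading
$(n-1)$-by-$(n-1)$ submatrix. The recurrence of \cite[Lemma 3.3]{BHVW} can be
written as
$$
P_A=x_n\Big(k\frac{\partial}{\partial y_n}
+\sum_{i=1}^{n-k}\frac{\partial}{\partial x_i}
+\sum_{j=1}^{n-1}\frac{\partial}{\partial y_j}\Big)\big(y_nP_{A^\circ}\big).
$$
So $P_A$ is discriminantal, by Lemma \ref{ops}(a,c). Substituting $x_i=1$ and
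$y_j=1+z_j$ gives $\per(1+a_{ij}z_j)$, whose complement is $\per(z_j+a_{ij})$.

(b) In Theorem \ref{perm} choose $\xi_j\in\{0,\ldots,n\}$ with
$\PP(\xi_j\geq i)=a_{ij}$ for $i\in[n]$. The set $S=\{j:\sigma(j)\leq\xi_j\}$ has
generating polynomial $\per(a_{ij}y_j+1-a_{ij})/n!$. An increasing event for $S$
is decreasing in the $\sigma(j)$, and a subset of $S$ that lies in the event is a
witness for it.

(c) Let $R$ be the set of columns with all entries in $[0,1]$. Let $q$ be the
permanent of the matrix with entries $(1-a_{ij})z_j+2a_{ij}$ for $j\in R$, and
$2z_j+a_{ij}-1$ for $j\notin R$. Its coefficients are nonnegative. It is obtained
from $\per(z_j+a_{ij})$ by substituting $z_j/(2-z_j)$ for $z_j$ when $j\in R$,
substituting $2z_j-1$ otherwise, and multiplying by $\prod_{j\in R}(2-z_j)$. Both
substitutions preserve the upper half-plane, so $q$ is nonzero and stable by the
main theorem of \cite{BHVW}. The noise in Proposition \ref{noise} acts on the
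$j$-th column by $1\mapsto(1+z_j)/2$, $z_j\mapsto z_j$ when $j\in R$, and by
$1\mapsto1$, $z_j\mapsto(1+z_j)/2$ otherwise. It therefore takes $q$ to
$\per(z_j+a_{ij})$.
\end{proof}

Parts (a) and (c) strengthen \cite[Corollary 4.10]{BHVW} for the matrices that
they cover. Now take $a_{ij}=1$ exactly when $i<j$. By \cite[Section 4.3]{BHVW},
the polynomial in (b) is then the multivariate Eulerian polynomial. So the set of
descent tops $\{\sigma(i):\sigma(i)>\sigma(i+1)\}$ of a random permutation has the
BK property, and by (a) this remains true when the descent tops are given
arbitrary positive weights. We do not know whether $\per(z_j+a_{ij})$ has the BK
property for every nonnegative matrix with weakly decreasing columns.

\subsection{Random tableaux.}

Lemma \ref{move} also reaches measures that are not strongly Rayleigh. The
\emph{content} of a tableau is the vector $\alpha$ in which $\alpha_j$ counts the
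entries equal to $j$. For semistandard tableaux of a fixed shape its generating
polynomial is a Schur polynomial, which need not be stable, as
$z_1^2+z_1z_2+z_2^2$ shows.

\begin{PROP}\label{kostka}
Let $\lambda$ be a partition with at most $n$ parts. Let $\mu$ be the law of the
content of a uniformly random semistandard tableau of shape $\lambda$ with entries
in $[n]$. Then \textup{(\ref{bk})} holds for all increasing
$\A,\B\subseteq\NN^n$. In particular, the content is negatively associated.
\end{PROP}
\begin{proof}
Let $V\subseteq(\CC^n)^{\otimes|\lambda|}$ be an irreducible $\GL_n$-module of
highest weight $\lambda$, and let $\Gamma$ be the unitary group. The weight space
$V_\alpha$ has dimension $\mu(\{\alpha\})\dim V$. Let $U$ and $W$ be the sums of
the $V_\alpha$ over $\A$ and over $\B$, and let $W_g=gW$.

Let $v\in V_\alpha$ with $\alpha\in\A\bx\B$. Choose $F$ so that $F$ is a witness
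for $\A$ and $[n]\setminus F$ is a witness for $\B$. For $g$ near the identity,
define $g_F\in\GL_n$ by $g_Fe_j=e_j$ for $j\in F$, and $g_Fe_j=ge_j$ otherwise.
Every weight $\beta$ that occurs in $g_Fv$ has $\beta_j\geq\alpha_j$ for $j\in F$,
so $g_Fv\in U$. Since $g^{-1}g_F$ fixes $e_j$ for $j\notin F$, we likewise have
$g_Fv\in gW$. Finally, $g_Fv\to v$ as $g$ tends to the identity. Letting $v$ run
through bases of these weight spaces, we obtain (iii) of Lemma \ref{move} with
$d=\mu(\A\bx\B)\dim V$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} J. van den Berg and A. Gandolfi,
\emph{BK-type inequalities and generalized random-cluster representations},
Probab. Theory Related Fields \textbf{157} (2013), 157--181.

\bibitem{BJ} J. van den Berg and J. Jonasson,
\emph{A BK inequality for randomly drawn subsets of fixed size},
Probab. Theory Related Fields \textbf{154} (2012), 835--844; arXiv:1105.3862.

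\bibitem{BK} J. van den Berg and H. Kesten,
\emph{Inequalities with applications to percolation and reliability},
J. Appl. Probab. \textbf{22} (1985), 556--569.

\bibitem{BL} C. Birkenhake and H. Lange,
\emph{Complex Abelian Varieties}, 2nd ed., Springer, Berlin, 2004.

\bibitem{BB} J. Borcea and P. Br\"and\'en,
\emph{The Lee--Yang and P\'olya--Schur programs. I. Linear operators preserving
stability}, Invent. Math. \textbf{177} (2009), 541--569.

\bibitem{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett,
\emph{Negative dependence and the geometry of polynomials},
J. Amer. Math. Soc. \textbf{22} (2009), 521--567.

\bibitem{BHVW} P. Br\"and\'en, J. Haglund, M. Visontai and D. G. Wagner,
\emph{Proof of the monotone column permanent conjecture},
in: Notions of Positivity and the Geometry of Polynomials,
Birkh\"auser, Basel, 2011, 63--78; arXiv:1010.2565.

\bibitem{Go} A. Goldman,
\emph{A note related to the CS decomposition and the BK inequality for discrete
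determinantal processes}, arXiv:1905.03579.

\bibitem{JP} K. Joag-Dev and F. Proschan,
\emph{Negative association of random variables, with applications},
Ann. Statist. \textbf{11} (1983), 286--295.

\bibitem{Jo} J. Jonasson,
\emph{The BK inequality for pivotal sampling a.k.a.\ the Srinivasan sampling
process}, Electron. Commun. Probab. \textbf{18} (2013), no. 35.

\bibitem{Ka} G. Kalai,
\emph{Algebraic shifting}, Adv. Stud. Pure Math. \textbf{33} (2002), 121--163.

\bibitem{Ke} A. S. Kechris,
\emph{Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem{LS} E. H. Lieb and A. D. Sokal,
\emph{A general Lee--Yang theorem for one-component and multicomponent
ferromagnets}, Comm. Math. Phys. \textbf{80} (1981), 153--179.

\bibitem{Li} T. M. Liggett,
\emph{Interacting Particle Systems}, Springer, New York, 1985.

\bibitem{LoS} L. Lov\'asz and M. Simonovits,
\emph{Random walks in a convex body and an improved volume algorithm},
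Random Structures Algorithms \textbf{4} (1993), 359--412.

\bibitem{Ly} R. Lyons,
\emph{Determinantal probability measures},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{98} (2003), 167--212.

\bibitem{Ma} K. Markstr\"om,
\emph{Closure properties and negatively associated measures violating the van den
Berg--Kesten inequality}, Electron. Commun. Probab. \textbf{15} (2010), 449--456.

\bibitem{Me} A. M\'esz\'aros,
\emph{A BK inequality for random matchings}, arXiv:2006.07234.

\bibitem{Mu} D. Mumford,
\emph{Abelian Varieties}, Oxford University Press, London, 1970.

\bibitem{Re} D. Reimer,
\emph{Proof of the van den Berg--Kesten conjecture},
Combin. Probab. Comput. \textbf{9} (2000), 27--32.

\end{thebibliography}

\end{document}
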